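# The Batchelor scale conjecture for stochastic Navier–Stokes flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a passive scalar advected by the two-dimensional Navier–Stokes equations with non-degenerate power-law noise decays at an exponential rate that stays bounded as the diffusivity κ tends to zero. The best previous bound on this rate was $\kappa^{-3-\epsilon}$. Together with known mixing estimates, our result shows that the length scale of the scalar is of order $\sqrt\kappa$ in time average. Our bound is the mean strain rate times a constant that depends on neither the viscosity nor the noise amplitude. A bound of this form holds for every Lyapunov exponent, so the transfer operator cocycle has infinitely many Oseledets spaces. The underlying estimate holds in every dimension $d\ge2$. It also applies to an arbitrarily small random perturbation of any sufficiently regular incompressible flow.

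## 1. Introduction

Let $u$ be a random, time-dependent, divergence-free vector field on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge2$. Let $S_t$ be the solution operator of

$$\partial_tf+u\cdot\nabla f=\kappa\Delta f,\qquad 0<\kappa\le1, \tag{1}$$

on the space $L^2_0$ of real mean-zero functions. We normalize Lebesgue measure to have mass one and write $\|\cdot\|$ for the $L^2$ norm.

If $u$ is stationary and ergodic, then $S_t$ is a cocycle of compact transfer operators. Its Lyapunov exponents, listed with multiplicity, are the deterministic limits

$$\lambda_n^\kappa=\lim_{t\to\infty}\tfrac1t\log s_n(S_t)\in[-\infty,0],$$

where $s_n$ is the $n$-th singular value [Ru]. The semi-invertible Oseledets theorem of González-Tokman and Quas [GQ1] attaches a finite-dimensional equivariant space to each finite exponent. It was proved in order to identify the structures responsible for slow mixing in forced flows.

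The abstract theorem does not say whether such structures exist, nor whether they survive as $\kappa\to0$. Both issues are real. For random Blaschke products, an arbitrarily small diffusion can send every nontrivial exponent to $-\infty$ [GQ2]. There are also deterministic flows for which (1) has superexponentially decaying solutions [Ro].

Put $\mathcal N(f)=\|\nabla f\|/\|f\|$. The energy identity reads

$$\log\frac{\|f_0\|}{\|f_t\|}=\kappa\int_0^t\mathcal N(f_s)^2\,ds. \tag{2}$$

Thus a decay rate of order one means that the scalar lives at Batchelor's length scale $\sqrt\kappa$ [Ba]. The *Batchelor scale conjecture* of Miles and Doering [MD], as formulated for stochastic Navier–Stokes flows in [HPRY, §1.2], asserts that $\lambda_1^\kappa$ is bounded below uniformly in κ.

### 1.1 Previous results

- For general Lipschitz flows, the classical lower bound on $\|f_t\|$ is doubly exponential in time [Po, MD].
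- For stochastic Navier–Stokes flows, Bedrossian, Blumenthal and Punshon-Smith [BBP1] proved the upper bound $\lambda_1^\kappa\le-\gamma<0$, uniformly for small κ.
- Hairer, Punshon-Smith, Rosati and Yi [HPRY] proved $\lambda_1^\kappa\ge-C_\epsilon\kappa^{-3-\epsilon}$ in two dimensions. To my knowledge this is the best previous lower bound. The uniform bound is listed as open by Punshon-Smith and Rosati [PR], who prove unique ergodicity of the projective process.
- Uniform lower bounds are known for velocities that are *white in time* and have finitely many modes, by Chemnitz and Chemnitz [CC] and Stacy [St]. Those proofs use the sign of an Itô correction in the scalar equation. This correction is absent when the velocity is a function of time.

I know of no earlier proof that $\lambda_2^\kappa>-\infty$ for stochastic Navier–Stokes flows, even at fixed κ.

### 1.2 Results

Let $(e_j)$ be the real orthonormal Fourier basis of mean-zero divergence-free fields, and let $k(j)$ be the wavevector of $e_j$. Let $W=(W^j)$ be independent Brownian motions, and put $QW=\sum_jq_je_jW^j$, where $\sum q_j^2<\infty$. Let $\mathsf P$ be the Leray projection, and set

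$$B(u,v)=\mathsf P(u\cdot\nabla v),\qquad A=-\nu\Delta+\nu'\Delta^2,\qquad \nu,\nu'\ge0,\quad\nu+\nu'>0.$$

Our main example is

$$du+(Au+B(u,u))\,dt=Q\,dW,\qquad q_j\asymp|k(j)|^{-\alpha},\quad\alpha>5d/2, \tag{3}$$

with either $d=2$, $\nu'=0$ (Navier–Stokes) or $d=3$, $\nu'>0$ (hyperviscous Navier–Stokes). This is the setting of [BBP1], and it contains that of [HPRY]. There is a unique stationary measure μ. We take $u_0\sim\mu$, independent of $W$, and write

$$\Gamma=\int\|\nabla u\|_\infty\,d\mu(u)$$

for the mean strain rate.

**Theorem A.** *Let $u$ solve (3). For each $n\ge1$ there are $\kappa_n>0$ and a constant $C_n$, the latter depending only on $n,d,\alpha$, such that the following hold with some $\gamma>0$ independent of κ and $n$.*

1. *We have $\inf_{0<\kappa\le1}\lambda_n^\kappa>-\infty$. For $\kappa\le\kappa_n$,*
$$-C_n\Gamma\le\lambda_n^\kappa\le\lambda_1^\kappa\le-\gamma .$$

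2. *For $\kappa\le\kappa_1$ and each nonzero $f_0\in L_0^2$, almost surely*
$$\frac\gamma\kappa\le\liminf_{t\to\infty}\frac1t\int_0^t\mathcal N(f_s)^2ds\le\limsup_{t\to\infty}\frac1t\int_0^t\mathcal N(f_s)^2ds\le\frac{C_1\Gamma}\kappa .$$

3. *For every $\kappa\in(0,1]$, the Oseledets splitting of the cocycle has infinitely many finite-dimensional summands.*

The inequalities involving γ come from [BBP1]. The remaining assertions are new.

Theorem A follows from a finite-time estimate that requires neither stationarity nor mixing. From now on we assume about the noise only that, for some $c_0,k_0,\alpha>0$,

$$|q_j|\ge c_0|k(j)|^{-\alpha}\quad\text{whenever }|k(j)|\ge k_0. \tag{4}$$

Write $U_t=1+\|u_t\|_{C^{3/2}}$. A **velocity process** is a divergence-free field $u$, progressively measurable for the completed filtration $(\mathcal F_t)$ of $W$, such that almost surely $U\in L^{20}_{\rm loc}[0,\infty)$ and

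$$u_t+\int_0^t\big(Au_s+\iota B(u_s,u_s)\big)\,ds=G_t+QW_t \tag{5}$$

as distributions, for almost every $t$. Here $\iota\in\{0,1\}$, and $G$ is any deterministic distribution-valued function. It contains the initial condition and any deterministic force.

For a finite-dimensional subspace $F\subset H^1\cap L^2_0$, put $\mathcal N(F)=\max_{f\in F\setminus\{0\}}\mathcal N(f)\ge1$.

**Theorem B.** *Let $n\ge1$ and $\delta\in(0,1]$. There are constants $C=C(n,d,\alpha)$ and $C_*=C_*(n,d,\alpha,\delta,\nu,\nu',c_0,k_0)$ with the following property. Let $u$ be a velocity process, let $\kappa\in(0,1]$, and let $F\subset H^1\cap L_0^2$ have dimension $n$. Then there is a random variable $R\ge0$ with $\mathbb P(R>x)\le e^{-x/4}$ such that almost surely, for all $t\ge0$ and all $f\in F$,*

$$\|S_tf\|\ge\mathcal N(F)^{-C}\exp\Big(-C\int_0^t\big(\|\nabla u_s\|_\infty+\delta U_s^{20}\big)ds-C_*(1+\kappa t)-R\Big)\|f\|.$$

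Since $C$ does not depend on the noise amplitude, arbitrarily weak noise enforces the Batchelor bound for any sufficiently regular flow.

**Corollary C.** *Let $b\in L^\infty([0,\infty);C^{3/2})$ be a deterministic divergence-free field. Let $z$ be the stationary solution of $dz=\Delta z\,dt+Q\,dW$, where $q_j=|k(j)|^{-\alpha}$ and $\alpha\ge d+1$. Let $u=b+\eta z$ with $\eta>0$. There is $\kappa_1=\kappa_1(b,\eta,d,\alpha)>0$ such that for $\kappa\le\kappa_1$ and each nonzero $f\in H^1\cap L^2_0$, almost surely*

$$\liminf_{t\to\infty}\frac1t\log\|S_tf\|\ge-C(d,\alpha)\big(\|\nabla b\|_{L^\infty_{t,x}}+\eta\,\mathbb E\|\nabla z_0\|_\infty\big).$$

The proof uses (4) in an essential way, so it does not cover spatially smooth noise or noise on finitely many modes. We also do not prove that $\lambda_n^\kappa$ converges as $\kappa\to0$.

### 1.3 The idea

Suppose $f$ has frequency $N\approx\kappa^{-1/2}$. A brief high-frequency fluctuation $h$ of the velocity scatters a little of $f$ to lower frequencies. This is the high-frequency stochastic instability of [HPRY]. The scattered part is polynomially small in $N$, and it is hard to follow in the presence of the rest of $f$.

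We therefore compare two noise paths that differ only by the fluctuation. The *difference* of the two scalars is initially close to $-h\cdot\nabla f$. For suitable $h$, a substantial part of this difference lies at frequency $N^{1-\varepsilon}$. A deterministic argument shows that this part survives for a time of order $\log N$. So the two scalars cannot both be very small at that time.

This gives a Gaussian small-ball estimate: the scalar loses a factor $N^{-O(1)}$ in a time of order $\log N$, which is a rate of order one. Spreading a polynomial loss over a logarithmic time is a device from the stochastic stability theory of Ledrappier and Young [LY] and Froyland, González-Tokman and Quas [FGQ]. Using $n+1$ independent fluctuations and a net argument, as in random matrix theory, we control all vectors of an $n$-dimensional space at once.

## 2. Conventions

Fix $n$ and δ, and put

$$m=n+1,\qquad J=100m,\qquad\varepsilon=1/J,\qquad s_0=2J+1,\qquad\theta=\varepsilon/(4K).$$

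Here $K=K(d,s_0)\ge1$ is the constant in the transport estimate (10) below. For a large real parameter $N$, put

$$M=\lceil N^{1-\varepsilon}\rceil,\qquad\tau=N^{-4}.$$

Constants $c,C$ depend only on $n,d,\alpha$. Constants $C_*$ may depend on all the parameters listed in Theorem B, but never on $\kappa$, $G$ or $N$. We write $X\lessapprox Y$ for $X\le C_*(\log N)^{C_*}Y$. All statements involving $N$ are for $N\ge N_*$, where $N_*\ge e$ is a sufficiently large constant of type $C_*$.

Define the clock

$$I(t)=\int_0^t\big(\|\nabla u_s\|_\infty+\delta U_s^{20}\big)\,ds.$$

Call a divergence-free path $u$ **admissible on $[0,T]$** if

$$\kappa T\le N^{\varepsilon-2}\qquad\text{and}\qquad I(T)\le\theta\log N.$$

For an admissible path,

$$e^{\int_0^T\|\nabla u\|_\infty}\le N^\theta,\qquad\int_0^TU^p\le\delta^{-1}\log N\quad(0\le p\le20),\qquad\int_0^{\tau\wedge T}U\lessapprox\tau N^{1/5}. \tag{6}$$

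The last bound is Hölder's inequality, since $\tau^{-1/20}=N^{1/5}$.

We use the standard facts that the propagator of (1) is a contraction on $L^1$ and on $L^2$, and that $H^1$ data give solutions in $C_tH^1\cap L^2_tH^2$ locally in time.

## 3. Deterministic estimates

### 3.1 Growth of the frequency

The first assertion of the next lemma is classical [Po, MD].

**Lemma 1.** *If $0\ne f\in H^1\cap L_0^2$, then $f_t=S_tf$ is nonzero for all $t$, and*

$$\mathcal N(f_t)\le\mathcal N(f_s)\exp\int_s^t\|\nabla u\|_\infty\qquad(s\le t). \tag{7}$$

*If moreover $\|f\|=1$, $\|\nabla f\|\le N$ and $u$ is admissible on $[0,T]$, then*

$$\|\nabla f_t\|\le N^{1+\theta}\quad(t\le T),\qquad\|f_t-f\|\le N^{-1/2}\quad(t\le\tau\wedge T). \tag{8}$$

*Proof.* As long as $f_t\ne0$, the $L^2$ and $H^1$ energy identities give

$$\frac d{dt}\log\mathcal N(f_t)\le\|\nabla u\|_\infty-\kappa\Big(\frac{\|\Delta f_t\|^2}{\|\nabla f_t\|^2}-\frac{\|\nabla f_t\|^2}{\|f_t\|^2}\Big).$$

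The bracket is nonnegative because $\|\nabla f_t\|^2\le\|f_t\|\|\Delta f_t\|$. This proves (7), and then (2) shows that $f_t$ cannot reach zero.

The first bound in (8) follows from (6) and (7). For the second, $\|f_t\|\le\|f\|$ gives

$$\|f_t-f\|^2\le2\langle f-f_t,f\rangle\le2\int_0^t(\kappa N+U_s)\|\nabla f_s\|\,ds\lessapprox\tau N^{2+\theta}=N^{\theta-2}.\qquad\square$$

### 3.2 Test functions that last for a logarithmic time

If $\partial_tg+u\cdot\nabla g-\kappa\Delta g=\phi$, then for any sufficiently regular ψ,

$$\frac d{dt}\langle g,\psi\rangle=\langle g,\mathcal E\rangle+\langle\phi,\psi\rangle,\qquad\mathcal E:=\partial_t\psi+u\cdot\nabla\psi+\kappa\Delta\psi. \tag{9}$$

The equation $\mathcal E=0$ is ill posed forward in time. We solve it approximately for data of frequency about $M$. For $q\in\{2,\infty\}$, write

$$|\psi|_s=\sum_{|\beta|\le s}M^{-|\beta|}\|\partial^\beta\psi\|_{L^q}.$$

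**Lemma 2.** *Let $u$ be admissible on $[0,T]$, let $q\in\{2,\infty\}$, and let $\psi_0$ be smooth. There is a function ψ on $[0,T]\times\mathbb T^d$, smooth in space and absolutely continuous in time, with initial value $\psi_0$, such that*

$$\sup_{t\le T}|\psi_t|_1\le N^\varepsilon|\psi_0|_{s_0},\qquad\int_0^T\|\mathcal E\|_{L^q}\le N^{-1/4}|\psi_0|_{s_0},\qquad\sup_{t\le\tau\wedge T}|\psi_t-\psi_0|_1\le N^{-1}|\psi_0|_{s_0}.$$

*Proof.* Normalize $|\psi_0|_{s_0}=1$. Let $v$ be the spatial convolution of $u$ with a fixed even mollifier at scale $1/M$. Then $v$ is divergence-free, and

$$\|u-v\|_\infty\le CM^{-3/2}U,\qquad\|\partial^\beta v\|_\infty\le C_\beta M^{|\beta|-1}\|\nabla u\|_\infty\quad(|\beta|\ge1).$$

Suppose $\partial_t\varphi+v\cdot\nabla\varphi=\phi$. The commutator $[\partial^\beta,v\cdot\nabla]\varphi$ is a sum of terms $\partial^{\beta'}v\cdot\nabla\partial^{\beta-\beta'}\varphi$ with $0\ne\beta'\le\beta$. Each has $L^q$ norm at most $CM^{|\beta|}\|\nabla u\|_\infty|\varphi|_{|\beta|}$. Transport by $v$ preserves $L^q$ norms. Hence there is $K=K(d,s_0)\ge1$ such that, with $\Lambda_t=\int_0^t\|\nabla u\|_\infty$,

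$$|\varphi_t|_s\le e^{K\Lambda_t}|\varphi_0|_s+\int_0^te^{K(\Lambda_t-\Lambda_{t'})}|\phi_{t'}|_s\,dt'\qquad(s\le s_0). \tag{10}$$

Let $\psi^0$ solve $(\partial_t+v\cdot\nabla)\psi^0=0$ with initial value $\psi_0$. For $1\le j<J$, let $\psi^j$ solve

$$(\partial_t+v\cdot\nabla)\psi^j=-\kappa\Delta\psi^{j-1}$$

with zero initial value. Set $\psi=\sum_{j<J}\psi^j$.

We have $|\Delta\varphi|_{s-2}\le dM^2|\varphi|_s$ and $\kappa M^2T\le4N^{-\varepsilon}$. So (10) and induction give

$$|\psi_t^j|_{s_0-2j}\le e^{K\Lambda_t}(d\kappa M^2t)^j\le N^{\varepsilon/4}(4dN^{-\varepsilon})^j.$$

Since $s_0-2j\ge3$, it follows that $\sum_j|\psi^j_t|_3\le N^\varepsilon$. This proves the first bound.

Next, $\mathcal E=\kappa\Delta\psi^{J-1}+(u-v)\cdot\nabla\psi$. Since $\varepsilon J=1$,

$$\int_0^T\|\mathcal E\|_{L^q}\le CN^{\varepsilon-1}+CN^\varepsilon M^{-1/2}\int_0^TU\le N^{-1/4}.$$

Finally, $|\partial_t\psi|_1\le C(MU+M^2)N^\varepsilon$. By (6), its integral over $[0,\tau\wedge T]$ is $\lessapprox N^{\varepsilon-2}$. ∎

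### 3.3 Velocity fields that scatter a given scalar

Let Π be the Fourier projection onto $\{|k|_\infty\le M\}$. For $a\in\mathbb R^m$, put

$$p_a(y)=\sum_{l=1}^ma_l\cos(ly),\qquad\psi_a(x)=\sum_{l=1}^m\frac{a_l\sin(lMx_1)}{lM}.$$

Then $\nabla\psi_a=p_a(Mx_1)\mathbf e$, where $\mathbf e$ is the first coordinate vector.

**Lemma 3.** *Suppose $\|f\|=1$, $\|\nabla f\|\le N$ and $\|\Pi f\|^2<1/2$. After relabelling the coordinates, there is an $m$-dimensional space $\mathcal H$ of real divergence-free fields, with Fourier support in $\{M<|k|\le N^2\}$, with the following property. For every $h\in\mathcal H$ there is a unit vector $a\in\mathbb R^m$ such that*

$$\langle h,f\nabla\psi_a\rangle\ge N^{-1/20}\|h\|. \tag{11}$$

*Proof.* Relabel the coordinates so that the part $f_*$ of $f$ with frequencies $|k_2|>M$ satisfies $\|f_*\|^2\ge1/(2d)$. Let $|a|=1$ and $g=p_a(Mx_1)f_*$. Then $g$ is the part of $p_a(Mx_1)f$ with $|k_2|>M$, and $\|\nabla g\|\le CN$.

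*Step 1: a sublevel estimate.* We claim that

$$|\{y\in\mathbb T:|p_a(y)|\le s\}|\le Cs^{1/(2m)}\qquad(0<s\le1/2). \tag{12}$$

Factor $|p_a(y)|=c_a\prod_{i=1}^r|e^{\mathrm iy}-z_i|$, where $1\le r\le2m$. Since $\max|p_a|\ge1/2$, we have $c_a\prod(1+|z_i|)\ge1/2$. So if $|p_a(y)|\le s$, then for some $i$,

$$|e^{\mathrm iy}-z_i|\le(2s)^{1/(2m)}(1+|z_i|).$$

When $(2s)^{1/(2m)}\le1/2$, this forces $|z_i|\le3$ and confines $y$ to an arc of length $Cs^{1/(2m)}$. For the remaining $s$, (12) is trivial.

*Step 2: a lower bound for $\|g\|$.* Let $\omega(x_1)$ be the average of $f_*^2$ over the other variables. Then $1/(2d)\le\int\omega\le1$ and $\int|\omega'|\le2N$.

Divide the circle into $M$ equal arcs. On each arc $\mathcal I$,

$$\sup_{\mathcal I}\omega\le C\int_{\mathcal I}(M\omega+|\omega'|).$$

By (12), the set $Z=\{x_1:|p_a(Mx_1)|\le s\}$ meets each arc in measure at most $Cs^{1/(2m)}/M$. Summing over the arcs gives

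$$\int_Z\omega\le Cs^{1/(2m)}N/M.$$

Take $s=c(M/N)^{2m}$, with $c$ so small that the right side is at most $1/(4d)$. Integrating over the complement of $Z$, we obtain $\|g\|\ge c(M/N)^{2m}$.

*Step 3: projection.* Let $\tilde g$ be the part of $g$ with $|k|\le N^2$. Then $\|g-\tilde g\|\le C/N\le\|g\|/2$, because $(M/N)^{2m}\ge N^{-1/50}$. Put $\mathsf Ta=\mathsf P(\tilde g\,\mathbf e)$. By the Cauchy–Schwarz inequality,

$$\|\mathsf Ta\|^2=\sum_{|k_2|>M,\ |k|\le N^2}\Big(1-\frac{k_1^2}{|k|^2}\Big)|\hat g(k)|^2\ge M^2\|\tilde g\|_{\dot H^{-1}}^2\ge\frac{M^2\|\tilde g\|^4}{\|\nabla\tilde g\|^2}.$$

Therefore $\|\mathsf Ta\|\ge c(M/N)^{4m+1}\ge N^{-1/20}$, since $(4m+1)\varepsilon\le9/200$.

The same formula defines a linear map $\mathsf T$ on $\mathbb R^m$, which we have just shown to be injective. Let $\mathcal H$ be its range. The field $\mathsf Ta$ is an orthogonal projection of $f\nabla\psi_a$, so $\langle\mathsf Ta,f\nabla\psi_a\rangle=\|\mathsf Ta\|^2$. Every $h\in\mathcal H$ is a nonnegative multiple of some $\mathsf Ta$ with $|a|=1$. This proves (11). ∎

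### 3.4 The response of the fluid

Let χ be the symmetric tent function on $[0,\tau]$ with integral one, extended by zero. Thus $0\le\chi\le2/\tau$ and $|\chi'|\le4/\tau^2$.

For a divergence-free field $h$ with Fourier support in $\{M<|k|\le N^2\}$, define a shift of the noise by

$$\zeta_h(t)=\int_0^tQ^{-1}\big(\chi'(s)h+\chi(s)Ah\big)\,ds.$$

By (4), this is well defined, and its Cameron–Martin norm satisfies

$$\|\zeta_h\|_{\rm CM}:=\|\dot\zeta_h\|_{L^2(\mathbb R_+;\ell^2)}\le C_*N^{2\alpha}\big(\tau^{-3/2}+\tau^{-1/2}N^8\big)\|h\|\le N^{2\alpha+11}\|h\|. \tag{13}$$

The linear map $h\mapsto\zeta_h$ is injective, since $\chi'+\lambda\chi\not\equiv0$ for every real λ.

**Lemma 4.** *Let $T\ge\tau$. Suppose that the paths $u$ and $u'$ satisfy (5) with noise paths $W$ and $W+\zeta_h$, and that both are admissible on $[0,T]$. Then $u'-u=\chi h+r$, where*

$$\int_0^T\|r_t\|\,dt\le N^{-1/4}\|h\|.$$

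*Proof.* Put $\mathcal Bz=B(u',z)+B(z,u)$, and let $V=U+U'$, where $U'=1+\|u'\|_{C^{3/2}}$. Subtracting the two equations gives

$$\partial_tr+Ar=-\iota(\mathcal Br+\chi\mathcal Bh),\qquad r_0=0.$$

The right side has mean zero and belongs to $L^2([0,T];L^2)$. So Duhamel's formula and the energy identity apply. If $\iota=0$, then $r=0$. Assume that $\iota=1$.

Write $\mathcal B$ in divergence form. Multiplication by a Lipschitz function is bounded on $H^s$ for $|s|\le1$, so

$$\|\mathcal Br\|_{H^{-1}}\le CV\|r\|,\qquad\|\mathcal Bh\|_{H^{-3/2}}\le CV\|h\|_{H^{-1/2}}\le CVM^{-1/2}\|h\|.$$

By (6),

$$X:=\int_0^\tau\chi\,\|\mathcal Bh\|_{H^{-3/2}}\,dt\lessapprox N^{1/5}M^{-1/2}\|h\|.$$

On mean-zero fields, $\|e^{-tA}\|_{H^{-s}\to L^2}\le C_*t^{-s/2}$ for $s\in\{1,3/2\}$. Let $t_1=\min(T,1/\log N)$. The kernels $t^{-3/4}$ and $t^{-1/2}$ have $L^{5/4}(0,t_1)$ norms at most $C$ and $Ct_1^{3/10}$ respectively. Duhamel's formula, with the inequalities of Young and Hölder, gives

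$$\|r\|_{L^{5/4}(0,t_1;L^2)}\le C_*X+C_*t_1^{3/10}\|V\|_{L^5(0,T)}\|r\|_{L^{5/4}(0,t_1;L^2)}.$$

By (6), the coefficient in the last term is at most $C_*(\log N)^{-1/10}\le1/2$. Hence $\int_0^{t_1}\|r\|\le C_*X$.

If $T>t_1$, choose $t_2\in[t_1/2,t_1]$ with $\|r_{t_2}\|\le C_*X\log N$. Since $t_2>\tau$, the term $\chi\mathcal Bh$ vanishes after $t_2$. Also $\langle B(u',r),r\rangle=0$. So for $t\ge t_2$,

$$\tfrac12\tfrac d{dt}\|r\|^2\le\|\nabla u\|_\infty\|r\|^2.$$

In either case, (6) now gives

$$\int_0^T\|r\|\lessapprox N^\theta X\lessapprox N^{\theta+1/5-(1-\varepsilon)/2}\|h\|.$$

The exponent is less than $-0.29$. ∎

### 3.5 The two scalars separate

**Proposition 5.** *Let $f$ and $\mathcal H$ be as in Lemma 3, and let $h\in\mathcal H$. Let $u,u',T$ be as in Lemma 4. Let $f_t$ and $f'_t$ solve (1) with velocities $u$ and $u'$ and common initial value $f$. Then*

$$\|f_T'-f_T\|\ge\|h\|.$$

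*Proof.* Put $w=u'-u=\chi h+r$ and $g_t=f_t'-f_t$. Then

$$\partial_tg+u\cdot\nabla g-\kappa\Delta g=-w\cdot\nabla f',\qquad g_0=0.$$

The $L^1$ contraction property, (8) and Lemma 4 give

$$\sup_{t\le T}\|g_t\|_{L^1}\le\int_0^T\|w_t\|\,\|\nabla f_t'\|\,dt\le2N^{1+\theta}\|h\|. \tag{14}$$

Choose $a$ as in (11). Apply Lemma 2 to $u$, with $q=\infty$ and $\psi_0=\psi_a$. Since $|\psi_a|_{s_0}\le C/M$,

$$\|\psi_T\|_\infty\le\frac{CN^\varepsilon}M,\qquad\sup_{t\le T}\|\nabla\psi_t\|_\infty\le CN^\varepsilon,\qquad\int_0^T\|\mathcal E\|_\infty\le\frac{CN^{-1/4}}M,$$

and $\|\nabla\psi_t-\nabla\psi_a\|_\infty\le C/N$ for $t\le\tau$.

By (9) and an integration by parts,

$$\langle g_T,\psi_T\rangle=\int_0^\tau\chi\,\langle h,f_t'\nabla\psi_t\rangle\,dt+\int_0^T\langle r_t,f_t'\nabla\psi_t\rangle\,dt+\int_0^T\langle g_t,\mathcal E_t\rangle\,dt.$$

We estimate the three integrals.

- By (8), the first differs from $\langle h,f\nabla\psi_a\rangle$ by at most $CN^{\varepsilon-1/2}\|h\|$.
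- By Lemma 4, the second has absolute value at most $CN^{\varepsilon-1/4}\|h\|$.
- By (14), the third has absolute value at most $CN^{\theta+\varepsilon-1/4}\|h\|$.

Each of these errors is at most $N^{-1/5}\|h\|$. So (11) gives

$$\tfrac12N^{-1/20}\|h\|\le\langle g_T,\psi_T\rangle\le CN^{2\varepsilon-1}\|g_T\|,$$

which implies the claim. ∎

## 4. Small-ball estimates

From now on $u$ is a velocity process.

**Proposition 6.** *Let $f\in L_0^2$ satisfy $\|f\|=1$ and $\|\nabla f\|\le N$. For every deterministic $T\ge\tau$ and every $\rho>0$,*

$$\mathbb P\big(u\text{ is admissible on }[0,T],\ \|S_Tf\|\le\rho\big)\le\big(2N^{2\alpha+11}\rho\big)^m.$$

*Proof.* We may assume $\rho<1/N$, since otherwise the right side exceeds one.

*Case 1: $\|\Pi f\|^2\ge1/2$.* Suppose $u$ is admissible. Apply Lemma 2 with $q=2$ and $\psi_0=\Pi f$, for which $|\psi_0|_{s_0}\le C$. By (9),

$$CN^\varepsilon\|S_Tf\|\ge\langle S_Tf,\psi_T\rangle\ge\tfrac12-CN^{-1/4}.$$

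Thus $\|S_Tf\|\ge1/N$, and the event is empty.

*Case 2: $\|\Pi f\|^2<1/2$.* Take the deterministic space $\mathcal H$ from Lemma 3. Choose a basis $h_1,\dots,h_m$ of $\mathcal H$ such that the $\zeta_{h_i}$ are orthonormal in the Cameron–Martin space. Put

$$\xi_i=\int_0^\infty\dot\zeta_{h_i}\cdot dW,\qquad W^\perp=W-\sum_i\xi_i\zeta_{h_i}.$$

Then ξ is a standard Gaussian vector in $\mathbb R^m$, independent of $W^\perp$. The path $u$ is a measurable function of $(W^\perp,\xi)$.

Fix $W^\perp$. Let $\Sigma\subset\mathbb R^m$ be the set of ξ for which (5) holds and the event in question occurs. Take $\xi,\xi'\in\Sigma$ and put $h=\sum(\xi_i'-\xi_i)h_i$. The two noise paths differ by $\zeta_h$, and both velocities are admissible. Proposition 5 gives $\|h\|\le2\rho$. By (13),

$$|\xi'-\xi|=\|\zeta_h\|_{\rm CM}\le2N^{2\alpha+11}\rho.$$

So Σ lies in a cube of side $2N^{2\alpha+11}\rho$. The Gaussian density is at most one, and (5) holds almost surely. Fubini's theorem completes the proof. ∎

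For a finite-dimensional subspace $F$, define its *loss* at time $t$ by

$$\ell(t,F)=-\log\min_{f\in F,\ \|f\|=1}\|S_tf\|.$$

It is nonnegative and nondecreasing in $t$. For $F\subset H^1\cap L_0^2$, it is finite by Lemma 1.

**Proposition 7.** *Let $\dim F=n$ and $\mathcal N(F)\le N$. Define the stopping time*

$$\sigma=\min\Big(N^{\varepsilon-2}/\kappa,\ \inf\{t:I(t)=\theta\log N\}\Big),$$

*and put $D=(n+1)(2\alpha+11)+6$. Then*

$$\mathbb P\big(\ell(\sigma,F)\ge D\log N+x\big)\le e^{-x}\qquad(x\ge0).$$

*Proof.* Put $\rho=N^{-D}e^{-x}<1/4$. Choose a ρ-net of the unit sphere of $F$ with at most $(3/\rho)^n$ points. Suppose $\ell(\sigma,F)\ge-\log\rho$. Since $S_\sigma$ is a contraction, some point $f$ of the net satisfies $\|S_\sigma f\|\le2\rho$.

The path $u$ is admissible on $[0,\sigma]$, so $\sigma\le\delta^{-1}\log N\le N$. Let $T=\tau\lfloor\sigma/\tau\rfloor$. By (2) and (7),

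$$\|S_Tf\|\le\exp(\kappa\tau N^{2+2\theta})\,\|S_\sigma f\|\le4\rho<1.$$

In particular $T\ne0$. Hence $T$ is one of at most $N^5$ positive multiples of τ, and $u$ is admissible on $[0,T]$.

Apply Proposition 6 to each of these deterministic times and each point of the net. The probability in question is at most

$$(3/\rho)^n\,N^5\,\big(8N^{2\alpha+11}\rho\big)^{n+1}\le N^D\rho=e^{-x}.\qquad\square$$

## 5. Proof of Theorem B

We iterate Proposition 7, adjusting $N$ at each step to the current frequency. Put $t_0=0$, and define recursively

$$F_i=S_{t_i}F,\qquad N_i=\max\big(N_*,\mathcal N(F_i)\big),\qquad L_i=\log N_i,$$

$$t_{i+1}=\min\Big(t_i+N_i^{\varepsilon-2}/\kappa,\ \inf\{t:I(t)-I(t_i)=\theta L_i\}\Big).$$

By Lemma 1, each $F_i$ is an $n$-dimensional subspace of $H^1\cap L^2_0$. The $t_i$ are finite stopping times. Write

$$\Delta_i=t_{i+1}-t_i,\qquad I_i=I(t_{i+1})-I(t_i),$$

and let $\ell_i$ be the loss of $F_i$ under the evolution from $t_i$ to $t_{i+1}$. Then

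$$\ell(t,F)\le\sum_{i=0}^j\ell_i\qquad\text{for }t\le t_{j+1}. \tag{15}$$

**Step 1: the frequencies control the losses.** The increments $W_{t_i+\cdot}-W_{t_i}$ form a Brownian motion independent of $\mathcal F_{t_i}$. Conditionally on $\mathcal F_{t_i}$, the field $u_{t_i+\cdot}$ is a velocity process driven by these increments, with $G_t$ replaced by

$$G_{t_i+t}+QW_{t_i}-\int_0^{t_i}\big(Au+\iota B(u,u)\big)\,ds.$$

Our constants do not depend on $G$, and $F_i,N_i$ are $\mathcal F_{t_i}$-measurable. So Proposition 7 gives

$$\mathbb P(\ell_i\ge DL_i+x\mid\mathcal F_{t_i})\le e^{-x}.$$

Put $D'=D+2$. Since $L_i\ge1$,

$$\mathbb E\big[e^{(\ell_i-D'L_i)/2}\mid\mathcal F_{t_i}\big]\le2/e<1.$$

The partial products of the variables $e^{(\ell_i-D'L_i)/2}$ therefore form a nonnegative supermartingale. By the maximal inequality, there is a random variable $R_0\ge0$ with $\mathbb P(R_0>x)\le e^{-x/2}$ such that

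$$\sum_{i=0}^j\ell_i\le D'\sum_{i=0}^jL_i+R_0\qquad\text{for all }j. \tag{16}$$

**Step 2: a recursion for the frequencies.** Put $\vartheta=\varepsilon/(16D')$. We may assume that $N_*$ was chosen so large that $\frac12\log(1/\vartheta)\le\frac\varepsilon8\log N_*$. We claim that, pathwise,

$$L_{i+1}\le\Big(1-\frac\varepsilon8\Big)L_i+\vartheta\ell_i+\frac2\theta I_i+N_*^5\kappa\Delta_i. \tag{17}$$

Suppose first that $I_i=\theta L_i$. Then (7) gives $L_{i+1}\le(1+\theta)L_i\le2I_i/\theta$, so (17) holds.

Otherwise $\kappa\Delta_i=N_i^{\varepsilon-2}$. Let $f_t$ be any nonzero solution with $f_{t_i}\in F_i$. By (2) and (7),

$$\ell_i\ge\kappa\int_{t_i}^{t_{i+1}}\mathcal N(f_t)^2\,dt\ge N_i^{\varepsilon-2-2\theta}\,\mathcal N(f_{t_{i+1}})^2.$$

We have $\theta\le\varepsilon/4$ and $\log\ell_i\le\vartheta\ell_i+\log(1/\vartheta)$. It follows that

$$\log\mathcal N(F_{i+1})\le\Big(1-\frac\varepsilon4\Big)L_i+\frac12\log\ell_i\le\Big(1-\frac\varepsilon8\Big)L_i+\vartheta\ell_i.$$

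It remains to bound $\log N_*$ by the right side of (17). If $N_i\ge N_*^2$, then $\log N_*\le L_i/2$. If $N_i<N_*^2$, then $\kappa\Delta_i\ge N_*^{-4}$, so $\log N_*\le N_*^5\kappa\Delta_i$. This proves (17).

**Step 3: summation.** Put

$$Y(t)=L_0+\frac2\theta I(t)+N_*^5\kappa t.$$

Summing (17) over $i<j$ gives

$$\frac\varepsilon8\sum_{i=0}^jL_i\le Y(t_j)+\vartheta\sum_{i=0}^j\ell_i. \tag{18}$$

Insert this in (16). Since $8D'\vartheta/\varepsilon=1/2$,

$$\sum_{i=0}^j\ell_i\le\frac{16D'}\varepsilon Y(t_j)+2R_0. \tag{19}$$

If the $t_j$ were bounded, then (18) and (19) would bound $\sum_iL_i$. This is impossible because $L_i\ge1$. So $t_j\to\infty$ almost surely.

Given $t\ge0$, choose $j$ with $t_j\le t\le t_{j+1}$. By (15) and (19),

$$\ell(t,F)\le\frac{16D'}\varepsilon\Big(\log\mathcal N(F)+\log N_*+\frac2\theta I(t)+N_*^5\kappa t\Big)+2R_0.$$

This is Theorem B, with $C=32D'/(\varepsilon\theta)$ and $R=2R_0$. ∎

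## 6. Proofs of Theorem A and Corollary C

Suppose a velocity process satisfies, almost surely,

$$\limsup_{t\to\infty}\frac1t\int_0^t\|\nabla u\|_\infty\le\Gamma,\qquad\limsup_{t\to\infty}\frac1t\int_0^tU^{20}\le\Theta, \tag{20}$$

with constants $\Gamma,\Theta\in(0,\infty)$. Apply Theorem B with $\delta=\min(1,\Gamma/\Theta)$. For every $n$-dimensional $F\subset H^1\cap L^2_0$ and every $\kappa\in(0,1]$, we obtain

$$\limsup_{t\to\infty}\frac{\ell(t,F)}t\le2C\Gamma+C_*\kappa\qquad\text{almost surely.} \tag{21}$$

The right side is at most $3C\Gamma$ once $\kappa\le C\Gamma/C_*$.

**Proof of Theorem A.** We use two known facts about (3).

- The equation has a unique global adapted solution in a Sobolev space $\mathbf H\subset C^3$, and a unique stationary measure μ [BBP1, Proposition 1.1]. The norm $\|u\|_{\mathbf H}$ has finite moments of all orders under μ; see the Lyapunov function estimates in [BBP2], and also [KS, Chapter 2] for $d=2$.
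- There are $\gamma,\kappa_0>0$ such that, for $\kappa\le\kappa_0$, we have $\|S_t\|_{L^2_0\to L^2_0}\le D_\kappa\kappa^{-1}e^{-\gamma t}$ for all $t$, with $D_\kappa$ almost surely finite [BBP1, Theorem 1.3].

Since μ is unique, the stationary process is ergodic. Birkhoff's theorem gives (20) with $\Theta=\mathbb EU_0^{20}$. Conditionally on $u_0$, the solution is a velocity process with $G_t=u_0$ and $\iota=1$. So (21) holds.

*Part 1.* The max–min principle gives $s_n(S_t)\ge e^{-\ell(t,F)}$ for any $n$-dimensional $F$. Hence

$$\lambda_n^\kappa\ge-2C\Gamma-C_*\kappa\qquad(0<\kappa\le1).$$

Take $C_n=3C$ and $\kappa_n=\min(1,\kappa_0,C\Gamma/C_*)$. The upper bound on $\lambda_1^\kappa$ is the second fact above.

*Part 2.* Let $0\ne f_0\in L^2_0$. The solution is in $H^1$ at positive times and is nonzero at small times by continuity. By Lemma 1, $f_1\ne0$. Condition on $u_0$ and on the noise up to time 1, and apply (21) to the span of $f_1$. Together with the second fact above, this places the lower and upper limits of $-t^{-1}\log\|f_t\|$ in $[\gamma,C_1\Gamma]$. Now use (2).

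*Part 3.* Extend $u$ to a two-sided stationary process. The time-one shift on its path space is invertible. It is also ergodic, since the velocity process is mixing [BBP2]. The operator $S_1$ is a compact contraction that depends continuously on the path. So the index of compactness of the cocycle is $-\infty$, while $\lambda_1^\kappa>-\infty$ by Part 1.

The cocycle is therefore quasi-compact, and [GQ1, Theorem 1] applies. It gives an equivariant splitting

$$L_0^2=V(\omega)\oplus\bigoplus_{j=1}^lY_j(\omega),\qquad1\le l\le\infty,$$

in which each $Y_j$ is finite-dimensional and all vectors of $V$ decay superexponentially.

If $l$ were finite, $V$ would have a finite deterministic codimension $n-1$. Any fixed $n$-dimensional $F\subset H^1\cap L^2_0$ would then almost surely contain a nonzero vector of $V$. This contradicts (21). ∎

**Proof of Corollary C.** The stationary Gaussian field $z$ lies in $H^s$ for all $s<\alpha+1-d/2$. Since $\alpha\ge d+1$, it lies in $C^{3/2}$, with finite moments of all orders. It is also ergodic. So $u=b+\eta z$ satisfies (20) with

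$$\Gamma=\|\nabla b\|_{L^\infty_{t,x}}+\eta\,\mathbb E\|\nabla z_0\|_\infty.$$

Conditionally on $z_0$, the field $u$ is a velocity process with $\iota=0$, $A=-\Delta$, noise coefficients $\eta q_j$, and

$$G_t=\eta z_0+b_t+\int_0^tAb_s\,ds.$$

Apply (21) with $n=1$. ∎
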